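\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\inn}{in}
\DeclareMathOperator{\out}{out}
\newcommand{\R}{\mathbb R}
\newcommand{\RS}{\mathcal R}

\title{Realization spaces of neighborly $4$-polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $4$-polytope is neighborly if its graph is complete. In 2014, Adiprasito and Padrol conjectured that the realization spaces of these polytopes are universal. We prove their conjecture up to retraction: every nonempty finite simplicial complex is a homotopy retract of the realization space of a neighborly $4$-polytope. We also settle the isotopy problem for this class, by finding neighborly $4$-polytopes with $N$ vertices whose realization spaces have $2^{\Omega(N)}$ components, and we show that deciding the polytopality of a neighborly $3$-sphere is NP-hard. The main tool is a sequence of six sewing operations that keeps a sphere neighborly and forces an inequality on one of its edge figures.
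\end{abstract}

\section{Introduction}

The realization space $\RS(P)$ of a polytope $P$ is the space of all polytopes of the same combinatorial type as $P$, up to a change of coordinates. In dimension three it is always contractible. In higher dimensions, Mn\"ev \cite{Mnev} showed that it can be stably equivalent, and hence homotopy equivalent, to any primary basic semialgebraic set defined over $\mathbb Z$. Richter-Gebert \cite{RG} obtained the same result for $4$-polytopes. The following conjecture of Adiprasito and Padrol \cite{AP} predicts that this behavior persists when every two vertices are required to form an edge.

\begin{conjecture}\label{conj}
Every open primary basic semialgebraic set defined over $\mathbb Z$ is stably equivalent to the realization space of a neighborly $4$-polytope.
\end{conjecture}

Building on work of Kortenkamp \cite{Kor}, Adiprasito and Padrol proved the analogous statement for neighborly polytopes of unbounded dimension. In dimension four, the simplicial polytope of \cite{BG} has a disconnected realization space, but it is not neighborly. The standard neighborly examples, namely the cyclic, sewn \cite{Shemer}, and Gale sewn \cite{Padrol} polytopes, all have contractible realization spaces \cite{AP}. To our knowledge, no neighborly $4$-polytope with a non-contractible realization space was known. Likewise, the polytopality of small neighborly $3$-spheres has been studied for decades \cite{AS,BGarms,Firsching}, but we know of no hardness result for this class.

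Call a space $A$ a \emph{homotopy retract} of a space $B$ if there are continuous maps $A\to B\to A$ whose composition is homotopic to the identity. In this case every homology group of $A$ is a direct summand of the corresponding group of $B$. We prove the following.

\begin{itemize}
\item Every nonempty finite simplicial complex, and hence every nonempty semialgebraic set, is a homotopy retract of the realization space of a neighborly $4$-polytope; see Theorem \ref{thm:retract}. The same holds in each dimension $d\geq4$; see Corollary \ref{cor:higher}.
\item There are neighborly $4$-polytopes with $O(n)$ vertices whose realization spaces have at least $2^n$ components; see Theorem \ref{thm:components}.
\item It is NP-hard to decide whether a neighborly $3$-sphere is polytopal; see Theorem \ref{thm:hard}.
\end{itemize}

The first result is Conjecture \ref{conj} in the form that Adiprasito, Padrol, and Theran \cite{APT} call weak universality. We do not prove stable equivalence, so the conjecture in its original form remains open.

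Our starting point is an idea that Novik and Zheng \cite[Section 4]{NZ} use to test polytopality, and which they trace to Perles and to Bagchi and Datta. Deleting a vertex of a neighborly $4$-polytope cannot create an edge, so the hole is filled by a stacked ball. Thus a sphere built by sewing can only be realized by carrying out the same sewing steps geometrically. We choose steps that are possible only if a certain convex polygon satisfies a prescribed inequality, and then encode Boolean formulas by such inequalities. The suggestion to look for universality in an edge figure is from \cite{AP}, and our basic insertion step is a case of Shemer's sewing that is also implicit in Padrol's construction. Multiplying inequalities around a cycle, as we do in Section 4.2, is in the spirit of the final polynomials of Bokowski and Richter \cite{BR}.

Section 2 collects background. In Section 3 we sew inequalities into spheres, and in Section 4 we translate formulas into inequalities. Section 5 contains the proofs of the main results and two open questions.

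\section{Review of realizations, polygons, and sewing}

We refer to \cite{Ziegler} for basic facts on polytopes. Unions of faces are written by juxtaposition; for instance, if $E$ is an edge, then $uvE=\{u,v\}\cup E$.

A \emph{realization} of a simplicial $3$-sphere $\Delta$ assigns vectors in $\R^5$ to the vertices so that they span a pointed cone with boundary complex $\Delta$. We identify vertices with their vectors. As in \cite{AP}, $\RS(\Delta)$ is the space of realizations modulo $\mathrm{GL}_5(\R)$, and $\RS(P)=\RS(\partial P)$. The \emph{functional of a facet} $F$ is the linear functional, unique up to a positive factor, that vanishes on $F$ and is positive on all other vertices. A vector is \emph{beneath} or \emph{beyond} $F$ if this functional is positive or negative on it, respectively. The facets that a given vector is not beneath form a connected subgraph of the dual graph, since they are the vertices of the dual polytope in a closed halfspace.

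A \emph{convex polygon} is a realization of a cycle in $\R^3$. For instance, in a realization of $\Delta$, the link of an edge becomes a convex polygon modulo the span of that edge. If $s$ is an arc of a convex polygon with ends $p,q$, we let $\ell_s=\pm\det(p,q,\cdot)$, with the sign that is positive on the vertices outside $s$. The \emph{ear} of an edge is the set of vectors that are beyond it and beneath its two neighbors. We use the following elementary facts.

\begin{enumerate}
\item[(P1)] If arcs $s,t$ have no common edge, then $\ell_s/\ell_t$ is strictly increasing as one travels along the boundary from $s$ to $t$.
\item[(P2)] If $z$ is in the ear of an edge $ef$, then inserting $z$ between $e$ and $f$ gives a convex polygon. For every other vertex $x$, we have $z=\alpha e+\beta f-\gamma x$ with $\alpha,\beta,\gamma>0$.
\item[(P3)] The lines of any three or more edges bound a convex polygon, and they appear on it in the same cyclic order.
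\end{enumerate}

A $3$-ball is \emph{stacked} if it is built from a tetrahedron by repeatedly gluing a tetrahedron with a new vertex along a boundary triangle. Its facets are exactly the $4$-cliques of its graph, and all of its edges lie on its boundary. Let $\Delta$ be a neighborly $3$-sphere, and let $B\subset\Delta$ be a stacked $3$-ball that contains all vertices of $\Delta$. \emph{Sewing} a new vertex $q$ onto $B$ replaces $B$ with the cone $\partial B*q$. The result $\Delta'$ is again a neighborly sphere. The next lemma is the form of \cite[Lemma 4.1 and Corollary 4.2]{NZ} that we need.

\begin{lemma}\label{lem:sew}
A vector configuration realizes $\Delta'$ if and only if its vectors other than $q$ realize $\Delta$, and $q$ is beyond the facets of $B$ and beneath all other facets of $\Delta$.
\end{lemma}

\begin{proof}
The ``if'' part is the beneath--beyond theorem. Conversely, consider a realization of $\Delta'$. By neighborliness, every nonzero linear dependence has at least three positive and three negative coefficients, so any five vertices are independent. Delete $q$. The facets of the smaller cone that $q$ is beyond form a ball $D$ with $\partial D=\lk(q)=\partial B$. Interior faces of $D$ are not faces of $\Delta'$, so all edges of $D$ lie in $\partial B$. Every facet of $D$ is therefore a $4$-clique of $B$, and $D\subseteq B$. Since the boundaries agree, $D=B$.
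\end{proof}

\section{Sewing inequalities into neighborly spheres}

All spheres in this section are neighborly and have a distinguished edge $YW$ whose link contains all remaining vertices. We call this link the \emph{rim}. In a realization, the rim is a convex polygon in $\R^5/\langle Y,W\rangle=\R^3$.

\subsection{The construction}

Let $E$ be an edge of the rim. The facets that contain $W$ but not $Y$ form a cone over a triangulated polygon. Together with $YWE$, they form a stacked ball containing all vertices. Sewing onto this ball is called a \emph{$W$-insertion in $E$}; it subdivides the rim edge $E$. A \emph{$Y$-insertion} is defined symmetrically. Insertions can always be realized, with the new rim vertex at any prescribed point of the ear of $E$. Indeed, for a $W$-insertion take any lift of this point and add $M'W-MY$, where $M'\gg M\gg0$.

Now orient the rim and fix edges $E_0=g'g$, $E_1=e_1f_1$, $E_2=e_2f_2$, $E_3=e_3f_3$, listed in this direction. They are distinct, except that we allow $E_2=E_3$. Let $\Pi$ be the set of rim edges other than $E_0$.

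\begin{definition}\label{def:gadget}
Perform a $W$-insertion of $u$ in $g'g$, a $Y$-insertion of $u'$ in $g'u$, a $W$-insertion of $v$ in $u'u$, and a $Y$-insertion of $v'$ in $u'v$. Then sew $r$ onto $B$, and finally sew $r'$ onto $B'$, where
\begin{align*}
B&=\{vWE: E\in\Pi\cup\{g'u',u'v'\}\}\cup\{uvE_1,\ YWE_2\},\\
B'&=\{v'YE: E\in\Pi\cup\{ug,vu\}\}\cup\{u'v'E_3,\ YrE_2,\ YWrf_2\}.
\end{align*}
Denote the six successive spheres by $\Sigma_1,\dots,\Sigma_6$.
\end{definition}

To justify this definition, we list the facets of $\Sigma_4$ that contain $v$ or $v'$ but not $YW$:
\begin{align*}
&uvE,\ vWE\quad (E\in\Pi\cup\{g'u'\}), && uvgW,\ \ uvv'Y, && uvu'v',\\
&u'v'E,\ v'YE\quad (E\in\Pi\cup\{ug\}), && u'v'g'Y,\ \ u'v'vW.
\end{align*}
Thus $\Sigma_4$ has the following edge links, where the dots stand for the path $\Pi$:
\begin{equation}\label{eq:links}
\begin{aligned}
\lk(uv)&=(Y,W,g,\dots,g',u',v'), & \lk(vW)&=(Y,u,g,\dots,g',u',v'),\\
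\lk(u'v')&=(W,Y,g',\dots,g,u,v), & \lk(v'Y)&=(W,u',g',\dots,g,u,v).
\end{aligned}
\end{equation}
The ball $B$ is the join of $vW$ with a path, followed by two facets that add $u$ and $Y$. The ball $B'$ is the join of $v'Y$ with a path, followed by three facets that add $u'$, $r$, and $W$. Both are stacked and contain all vertices present at their stage. In the rim of $\Sigma_6$, the edge $E_0$ has become the path $g',u',v',v,u,g$, and $E_2$ has become $e_2,r,r',f_2$.

\subsection{A necessary condition}

In a realization of $\Sigma_6$, put $T=\ell_{vu}$, $S=\ell_{v'v}$, and $T'=\ell_{u'v'}$, regarded as functionals on $\R^5$. By (P1), the functions
\[\xi=T/S\qquad\text{and}\qquad\xi'=S/T'\]
increase along the rim from $g$ to $g'$.

\begin{lemma}\label{lem:nec}
Every realization of $\Sigma_6$ satisfies $\dfrac{\xi(e_1)}{\xi(r)}+\dfrac{\xi'(r')}{\xi'(f_3)}<1$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:sew}, the realization restricts to realizations of $\Sigma_5$ and $\Sigma_4$. Let $H$ and $H'$ be the functionals of the facets $uvv'Y$ and $u'v'vW$ of $\Sigma_4$. These facets lie in $B'$ and $B$, respectively, so $H(r')<0$ and $H'(r)<0$.

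Apply (P1) to the four links in \eqref{eq:links}. It shows that along $\Pi$, from $g$ to $g'$, the ratios $H/S$ and $H'/T'$ increase, while $H/T$ and $H'/S$ decrease. By Lemma \ref{lem:sew}, $r$ is in the ear of $E_1$ in $\lk(uv)$. Similarly, $r'$ is in the ear of $E_3$ in $\lk(u'v')$, because the three facets that define this ear survive in $\Sigma_5$. Hence by (P2),
\begin{equation}\label{eq:pins}
(H/T)(r)<(H/T)(e_1),\qquad (H'/T')(r')<(H'/T')(f_3).
\end{equation}

Since $r'$ is beyond the adjacent facets $v'YE_2$ and $YrE_2$ of $\Sigma_5$, we can write
\[\lambda r+r'=x+\mu Y-\nu v',\qquad\text{where } x\in\langle e_2,f_2\rangle \text{ and } \lambda,\nu>0.\]
Applying a functional that supports the edge $E_2$ gives $\mu>0$. Both $r$ and $r'$ are in the ear of $E_2$ in the rim of $\Sigma_4$, so by (P2), $x$ is a positive combination of $e_2$ and $f_2$. In particular, $H(x),H'(x)>0$. Now \eqref{eq:pins} and the monotonicity of $H/S$ and $H'/S$ give
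\begin{align*}
H(x)<\lambda H(r)&<\lambda S(r)\,\frac{\xi(r)}{\xi(e_1)}\,\frac{H(e_1)}{S(e_1)}\leq\lambda S(r)\,\frac{\xi(r)}{\xi(e_1)}\,\frac{H(x)}{S(x)},\\
H'(x)<H'(r')&<S(r')\,\frac{\xi'(f_3)}{\xi'(r')}\,\frac{H'(f_3)}{S(f_3)}\leq S(r')\,\frac{\xi'(f_3)}{\xi'(r')}\,\frac{H'(x)}{S(x)}.
\end{align*}
The two summands in the statement are therefore smaller than $\lambda S(r)/S(x)$ and $S(r')/S(x)$. These add up to $1$, since $S$ vanishes on $Y$ and $v'$.
\end{proof}

\subsection{A sufficient condition}

For a converse, start with a realization of the original sphere and choose the following planar data: rim positions $\bar u,\bar u',\bar r,\bar r'$ that keep the rim convex, a point $\bar b$ in the ear of $\bar u'\bar u$, and interior points $x_1$ of $E_1$ and $x_3$ of $E_3$. In this subsection, $T,S,T'$ are the functionals of the lines $\bar u\bar b$, $\bar u'\bar u$, $\bar u'\bar b$, positive on $\Pi$. As before, $\xi=T/S$ and $\xi'=S/T'$.

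\begin{lemma}\label{lem:suff}
Assume that $a=\xi(\bar r)/\xi(x_1)-1$ and $a'=\xi'(x_3)/\xi'(\bar r')-1$ are positive and that $aa'>4$. Then $\Sigma_6$ has a realization whose rim consists of the old rim, the points $\bar u,\bar u',\bar r,\bar r'$, and points on the segments $\bar u\bar b$ and $\bar u'\bar b$ representing $v$ and $v'$.
\end{lemma}

\begin{proof}
Realize the first two insertions at $\bar u,\bar u'$. Call this realization of $\Sigma_2$ \emph{initial}, and let $\mathbf y,\mathbf w$ be its vectors for $Y,W$. We replace them with
\[Y=\mathbf y+\mathbf w/2,\qquad W=\mathbf w+\mathbf y/2.\]
The dependence among $\mathbf y$, $\mathbf w$, and any four rim vertices has two signs of each kind on the rim. By neighborliness, its signs at $\mathbf y$ and $\mathbf w$ are opposite, so these two vectors lie on the same side of the hyperplane spanned by the four. Hence the replacement changes the sign of no determinant, and we still have a realization of $\Sigma_2$. In it, $\mathbf w$ is beyond the facets that contain $W$ but not $Y$, and beneath those that do not contain $W$. The symmetric statement holds for $\mathbf y$.

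Let $\tau\in\R^5$ be a lift of $\bar b$, and let $\tau'=\sqrt{a'/a}\,\tau$. Choose lifts of $\bar r$ and $\bar r'$ of the form
\[r_0=\alpha x_1+\beta u+\gamma\tau,\qquad r_0'=\alpha'x_3+\beta'u'+\gamma'\tau',\]
where $x_1,x_3$ are taken on the edges $E_1,E_3$ in $\R^5$. Applying $T$, $T'$, and $S$ gives $\alpha,\alpha'>0$ and
\begin{equation}\label{eq:gamma}
\gamma S(\tau)=-aS(r_0),\qquad \gamma'S(\tau')=-a'S(r_0').
\end{equation}
As $S(\tau)<0$, we have $\gamma,\gamma'>0$. For a large number $K$, put
\begin{align*}
\zeta&=K\mathbf w+\tau, & v&=u+\epsilon\zeta, & r&=r_0+\gamma K\mathbf w-\delta Y,\\
\zeta'&=K\mathbf y+\tau', & v'&=u'+\epsilon'\zeta', & r'&=r_0'+\gamma'K\mathbf y-\delta W.
\end{align*}
The positive numbers $\epsilon,\epsilon',\delta$ are chosen small, in this order, after $K$. We check the conditions of Lemma \ref{lem:sew} by letting them tend to $0$ and then letting $K\to\infty$.

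Five checks involve a facet $F$ whose functional tends to that of a line in the plane of the rim. In each of them, the vector to be tested is congruent, modulo the span of $F$, to a vector that does not depend on $K$. Here $E_2^+$ is the rim edge of $\Sigma_4$ that follows $E_2$.
\[
\begin{array}{c|c|c|c|c}
F&\text{tested vector}&\text{congruent vector}&\text{limit functional}&\text{result}\\ \hline
uvu'Y&\zeta'&\tau'+\tau/2&S&\text{beyond}\\
u'v'g'Y&r&r_0+2\gamma\tau'&\ell_{g'u'}&\text{beneath}\\
u'v'vW&r&r_0+\gamma\tau'/2&S&\text{beyond}\\
YrE_2&r'&r_0'+\gamma'r_0/(2\gamma)&\ell_{E_2}&\text{beyond}\\
WrE_2^+&r'&r_0'+2\gamma'r_0/\gamma&\ell_{E_2^+}&\text{beneath}
\end{array}
\]
In the third row, \eqref{eq:gamma} gives the value $S(r_0)(1-\sqrt{aa'}/2)<0$. In each other row, the limit functional has the same sign on both summands.

\emph{The vertex $v$.} Only facets containing $u$ need to be checked. If such a facet contains $YW$, then $v$ is on the same side of it as $\tau$, and otherwise on the same side as $\mathbf w$. Thus we obtain $\Sigma_3$.

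\emph{The vertex $v'$.} The symmetric argument handles all facets of $\Sigma_3$ that contain $u'$ but not $uv$. Two facets remain. One is $uvu'Y$, which is in the table. The other is $uvg'u'$. Its hyperplane tends to that of the initial facet $u\mathbf wg'u'$, and $\mathbf y$ is beneath this facet. Thus we obtain $\Sigma_4$.

\emph{The vertex $r$.} Among the facets containing $YW$, it is beyond $YWE_2$ and beneath the others. Modulo $\langle u,v\rangle$ we have $r\equiv\alpha x_1-\delta Y$. So among the facets containing $uv$, it is beyond $uvE_1$ and beneath the others. The hyperplane of a facet that contains none of $YW$, $uv$, $u'v'$ tends to that of a facet of $\Sigma_2$, and $r$ is on the same side as $\mathbf w$. Hence $r$ is beyond such a facet if it contains $W$, and beneath it otherwise. For $E\in\Pi\cup\{ug\}$, the hyperplane of $u'v'E$ tends to that of the initial facet $u'\mathbf yE$, so $r$ is beneath it. The two remaining facets are in the table. Thus $r$ is beyond exactly the facets of $B$ and beneath the rest.

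\emph{The vertex $r'$.} By symmetry, $r'$ is on the required side of every facet of $\Sigma_5$ that does not contain $r$. By the connectivity noted in Section 2, it remains to check the facets containing $r$ that belong to $B'$ or are adjacent to it. For $YWrf_2$ and $YWe_2r$, use the convexity of the rim. The facets $YrE_2$ and $WrE_2^+$ are in the table. The last one is $vrE_2$. Its hyperplane tends to that of the initial facet $u\mathbf wE_2$, so $r'$ is beneath it. Thus we obtain $\Sigma_6$.
\end{proof}

\subsection{Systems of comparisons}

\begin{definition}
A \emph{comparison} on a cycle $C$ consists of a direction and vertices $b,d,p,q$ such that, traveling from $b$ in this direction, we meet the distinct vertices $b^+,d,p,q,b^-$ in this order. Here $b^\pm$ are the neighbors of $b$. Given a convex polygon realizing $C$, put $X=\ell_{bb^+}/\ell_{b^-b}$. The comparison \emph{holds} if
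\[X(d)+X(p)<X(q),\]
and it \emph{holds strongly} if
\[\big(X(p)-X(d)\big)\big(X(q)-X(p)\big)>16\,X(d)X(p).\]
\end{definition}

\begin{proposition}\label{prop:system}
Given a cycle $C$ with $n$ vertices and $m$ comparisons on it, one can construct in polynomial time a neighborly $3$-sphere $\Delta$ with $2n+6m+2$ vertices and the following properties.
\begin{enumerate}
\item Each point of $\RS(\Delta)$ determines a convex polygon realizing $C$, up to linear maps and positive scalings of the vertices. It depends continuously on the point, and all comparisons hold in it.
\item Let $Z$ be a compact space. Every continuous family of convex polygons in the affine plane, indexed by $Z$, in which all comparisons hold strongly arises in this way from a continuous map $Z\to\RS(\Delta)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $C_0$ be the $2n$-cycle that has a \emph{corner edge} for each vertex of $C$ and a \emph{side edge} for each edge of $C$. Starting from the boundary of a simplex, use insertions to build a sphere with rim $C_0$. Then apply Definition \ref{def:gadget} once for each comparison, with the rim oriented in its direction. Take for $E_0$ the corner edge of $b$, for $E_1$ and $E_2$ the side edges leaving $d$ and $p$, and for $E_3$ the side edge entering $q$. After this step, $v'v$ takes over as the corner edge of $b$, and $r'f_2$ takes over from $E_2$ as a side edge. Let $\Delta$ be the final sphere.

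For part 1, a realization of $\Delta$ restricts to a realization of every intermediate sphere by Lemma \ref{lem:sew}. By (P3), the lines of the side edges of $C_0$ bound a convex polygon realizing $C$. Fix a comparison, and consider the rim just after the corresponding step. On the part of this rim that runs from $e_1$ to $f_3$,
\[X=(\ell_{bb^+}/T)\cdot\xi\cdot\xi'\cdot(T'/\ell_{b^-b})\]
is a product of four positive increasing functions, by (P1). Lemma \ref{lem:nec} then yields
\[1>\frac{X(e_1)}{X(r)}+\frac{X(r')}{X(f_3)}>\frac{X(e_1)+X(e_2)}{X(f_3)}\geq\frac{X(d)+X(p)}{X(q)}.\]

For part 2, first consider a single polygon. Realize $C_0$ by cutting off its vertices very slightly. We maintain two conditions, with any prescribed accuracy: the current side edges are close to the sides of the polygon, and the two neighbors of each current corner edge span lines close to the corresponding sides.

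Consider the next comparison, and put $\sigma=X(p)$. The ear of $E_0$ is a triangle whose outer sides lie on lines close to $bb^+$ and $b^-b$. Cut off its apex by a line whose functional is close to $\ell_{bb^+}+\sigma\ell_{b^-b}$. Choose $\bar u,\bar u'$ on this line, inside the ear and very close to its outer sides. Choose $\bar b$ very close to the apex of the ear of $\bar u'\bar u$. Then, up to positive factors, $\xi$ is close to $X/(X+\sigma)$ and $\xi'$ is close to $X+\sigma$. Take $x_1$ near $e_1$ and $x_3$ near $f_3$. Take $\bar r,\bar r'$ near $e_2$, and much nearer still to the edge $E_2$. Then $a,a'>0$, and $aa'$ is close to
\[\frac{X(p)-X(d)}{2X(d)}\cdot\frac{X(q)-X(p)}{2X(p)}>4.\]
Lemma \ref{lem:suff} applies, and both conditions are preserved.

All choices here and in Lemma \ref{lem:suff} can be made by formulas that are continuous in the polygon. They involve finitely many constants, each of which has to be small or large enough, given the previous ones, for finitely many strict inequalities to hold. By compactness, the same constants work for all of $Z$.
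\end{proof}

\section{Encoding formulas in convex polygons}

A \emph{monotone formula} $\Phi$ on the variables $1,\dots,n$ consists of \emph{positive} and \emph{negative clauses}, all of which are nonempty subsets of $[n]$. A truth assignment satisfies $\Phi$ if every positive clause contains a true variable and every negative clause contains a false one. Let $k$ be the largest size of a clause, and let $|\Phi|$ be $n$ plus the total size of the clauses.

\subsection{The cycle and its comparisons}

We assemble a cycle from paths called \emph{blocks}. A \emph{single block} is a path $a,b,c,d$. It carries one \emph{node}, the pair of arcs $\{ab,cd\}$. A \emph{double block} is a path $a,b,x,v,z,c,d$. It carries two nodes, $\{ab,vz\}$ and $\{xv,cd\}$. If $s$ is an arc of a node, then $\bar s$ denotes the other arc. The end of $s$ that faces $\bar s$ within the block is its \emph{inner end} $\iota_s$, and the other end is its \emph{outer end} $o_s$. The two arcs of each node $e$ will be labeled $\inn e$ and $\out e$. The node is \emph{straight} if $\out e$ comes first in its block, and \emph{twisted} otherwise. Nodes of single blocks will always be straight.

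Start with a single block, and call its node $\rho$. To make a \emph{fork} at a straight node $e$, append a single block with node $h$. Then append a double block with nodes $f=\{ab,vz\}$ and $g=\{xv,cd\}$, where $\inn f=vz$ and $\inn g=xv$. Draw arrows
\[e\to f,\qquad e\to g,\qquad g\to h.\]
Thus $g$ is twisted, $\inn f\cup\inn g$ is an arc, and $f,h$ are straight. We call $f,h$ the \emph{exits} of the fork.

For each positive clause $P$, make $|P|-1$ forks, the first at $\rho$ and each later one at an unused exit of an earlier fork for $P$. This leaves $|P|$ unused exits, where $\rho$ counts as the exit if $|P|=1$. When all positive clauses are done, append a single block for each variable. Draw arrows from the unused exits for $P$ bijectively to the nodes of the variables in $P$.

For the negative clauses, make the same construction starting from a new node $\rho'$ and ending at the same variable nodes. Then mirror it: reverse the order of its vertices, reverse its arrows, exchange the labels $\inn$ and $\out$ on its nodes, and append its blocks after those of the variables.

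Join all blocks into a cycle $C$, with one \emph{spare} vertex between each two consecutive blocks. Finally, draw an arrow $\rho'\to\rho$, and subdivide $\inn\rho$ into $2k^2$ edges.

For an arc $s$ of a node and an arc $t$ in another block, let $\langle s,t\rangle$ be the comparison in which $b=\iota_s$, the direction points from $s$ toward $\bar s$, $d=o_{\bar s}$, and $p,q$ are the ends of $t$. For each arrow $e\to f$ we impose
\[\langle\out e,\inn f\rangle\qquad\text{and}\qquad\langle\inn f,\out e\rangle,\]
with the following exceptions.
\begin{itemize}
\item At a fork, $\langle\out e,\inn f\rangle$ and $\langle\out e,\inn g\rangle$ are replaced by the single comparison $\langle\out e,\inn f\cup\inn g\rangle$. Mirrored forks are treated in the mirrored way.
\item The comparison $\langle\out\rho',\inn\rho\rangle$ is replaced by the $2k^2$ comparisons $\langle\out\rho',t\rangle$, where $t$ is an edge of $\inn\rho$.
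\end{itemize}
Let $\Delta_\Phi$ be the sphere that Proposition \ref{prop:system} assigns to this system. It has $O(|\Phi|+k^2)$ vertices.

\subsection{From polygons to truth values}

Fix a convex polygon in which all comparisons hold. For an arc $s$ of a node and a disjoint arc $t$ with ends $p,q$, define
\[m(s,t)=\frac{|\det(\iota_s,p,q)|}{\ell_s(p)\,\ell_s(q)}.\]
With $b=\iota_s$ and $\tilde X=\ell_{bb^+}/\ell_s$, this equals $|\tilde X(q)-\tilde X(p)|$ up to a factor that depends only on $s$. In particular, $m(s,t)$ is additive in $t$. Moreover,
\begin{equation}\label{eq:m}
\text{if }\langle s,t\rangle\text{ holds, then } m(s,t)>m(s,\bar s).
\end{equation}
Indeed, $\tilde X$ is proportional to $X/(1-\kappa X)$ for some $\kappa\geq0$, and $\kappa=0$ unless $s=\inn\rho$. This function of $X$ is increasing and superadditive, so $\tilde X(q)-\tilde X(p)>\tilde X(o_{\bar s})\geq\tilde X(o_{\bar s})-\tilde X(\iota_{\bar s})$.

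For disjoint arcs $s,t$ of nodes, put $D(s,t)=\ell_s(o_t)\,\ell_t(o_s)$. The inner ends cancel in the product
\begin{equation}\label{eq:D}
m(s,t)\,m(t,s)=1/D(s,t).
\end{equation}
The function $D$ satisfies a Ptolemy-type inequality.

\begin{lemma}\label{lem:ptolemy}
If $1,2,3,4$ are disjoint arcs of nodes in cyclic order, then $D(1,3)D(2,4)$ is larger than both $D(1,2)D(3,4)$ and $D(2,3)D(1,4)$.
\end{lemma}

\begin{proof}
By (P1), $\ell_1(o_2)\ell_4(o_3)<\ell_1(o_3)\ell_4(o_2)$ and $\ell_3(o_4)\ell_2(o_1)<\ell_3(o_1)\ell_2(o_4)$. Multiplying these gives the first claim. The second follows by rotating the labels.
\end{proof}

\begin{lemma}\label{lem:cycle}
For every simple directed cycle of arrows,
\[\prod_{e\to f}D(\out e,\inn f)>\prod_e D(\inn e,\out e),\]
where the products are over the arrows and the nodes of the cycle.
\end{lemma}

\begin{proof}
For consecutive nodes $e\to g\to h$, suppose that the pairs $\{\out e,\inn g\}$ and $\{\out g,\inn h\}$ interlace. Then by Lemma \ref{lem:ptolemy},
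\[D(\out e,\inn g)\,D(\out g,\inn h)>D(\out e,\inn h)\,D(\inn g,\out g),\]
so it suffices to prove the inequality for the cyclic sequence with $g$ omitted. This applies to the twisted node of a fork, where the order is $\out e,\inn h,\inn g,\out g$, and to its mirror image. After the twisted nodes are omitted, the remaining ones are straight and appear on $C$ in their cyclic order. They include $\rho$, $\rho'$, and a variable node. For three consecutive straight nodes the order is $\out e,\out g,\inn g,\inn h$, so we can continue until three nodes remain. Label their arcs $1,\dots,6$ in order, and write $D_{ij}=D(i,j)$. Three more applications of Lemma \ref{lem:ptolemy} give
\[D_{14}D_{25}D_{36}>D_{15}D_{24}D_{36}>D_{15}D_{26}D_{34}>D_{12}D_{56}D_{34}.\qedhere\]
\end{proof}

Give the arrows $e\to f$ and $e\to g$ of a fork weights that add up to $1$ and are proportional to $m(\out e,\inn f)$ and $m(\out e,\inn g)$. Treat mirrored forks in the mirrored way. For a positive or negative clause $Q$ and $i\in Q$, let $\alpha_{Q,i}$ be the product of the weights on the path through the forks for $Q$ that connects $\rho$, respectively $\rho'$, with the variable $i$. The weights are invariant under linear maps and positive scalings. So by Proposition \ref{prop:system}, each $\alpha_{Q,i}$ is a positive continuous function on $\RS(\Delta_\Phi)$.

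\begin{proposition}\label{prop:alpha}
For every clause $Q$, we have $\sum_{i\in Q}\alpha_{Q,i}=1$. If $i$ lies in a positive clause $P$ and in a negative clause $N$, then $\alpha_{P,i}\,\alpha_{N,i}<1/(2k^2)$.
\end{proposition}

\begin{proof}
The first claim is immediate. For the second, consider the directed cycle that runs from $\rho$ through the forks for $P$ to $i$, and then through the forks for $N$ to $\rho'$. By \eqref{eq:D} and Lemma \ref{lem:cycle},
\[\prod_{e\to f}\frac{m(\out e,\inn f)}{m(\out e,\inn e)}\cdot\prod_{e\to f}\frac{m(\inn f,\out e)}{m(\inn f,\out f)}<1.\]
We bound the factors by \eqref{eq:m} and additivity. In the first product, the factor of a weighted arrow of a fork for $P$ exceeds its weight, the factor of $\rho'\to\rho$ exceeds $2k^2$, and all other factors exceed $1$. Thus the first product exceeds $2k^2\alpha_{P,i}$. In the same way, the second exceeds $\alpha_{N,i}$.
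\end{proof}

\subsection{From truth values to polygons}

\begin{proposition}\label{prop:section}
Let $Z$ be a compact space and $y\colon Z\to\R^n$ a continuous map. Assume that at each point of $Z$, every positive clause contains an $i$ with $y_i\geq1$ and every negative clause contains an $i$ with $y_i\leq-1$. Then for each $\eta>0$ there is a continuous map $\phi\colon Z\to\RS(\Delta_\Phi)$ such that $\alpha_{P,i}(\phi(z))<\eta$ whenever $P$ is a positive clause, $i\in P$, and $y_i(z)\leq0$.
\end{proposition}

\begin{proof}
We assign to each arc $s$ of a node two exponents, $\theta(s)$ and $\omega(s)$, both continuous on $Z$. They will control the exterior angle at $\iota_s$ and the length of $s$. Let $L$ be the number of nodes. For the node $e$ of the variable $i$, put
\[\theta(\inn e)=2L\max(y_i,0),\qquad\theta(\out e)=2L\max(-y_i,0).\]
For all other arcs, put $\theta=0$. By convention, $\omega$ of a union of two arcs is the smaller of the two values, and $\omega(t)=\omega(\inn\rho)$ for an edge $t$ of $\inn\rho$. We want
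\begin{equation}\label{eq:exp}
\omega(\bar s)\geq1+2\theta(s)-\theta(\bar s)+\omega(t)\qquad\text{for every imposed }\langle s,t\rangle.
\end{equation}

Fix a large constant $\Omega$, and put $\omega(\inn\rho')=\Omega$. The arrows other than $\rho'\to\rho$ form no directed cycle, so for $e\neq\rho'$ we can define recursively
\[\omega(\inn e)=1+2\theta(\out e)-\theta(\inn e)+\max\{\omega(t):\langle\out e,t\rangle\text{ is imposed}\},\]
where an empty maximum is $\Omega$. A fork takes the smaller of its two values, and every positive clause contains an $i$ with $y_i\geq1$. Hence
\begin{equation}\label{eq:root}
\omega(\inn\rho)\leq\Omega+L-2L=\Omega-L.
\end{equation}
So \eqref{eq:exp} also holds for $s=\out\rho'$. The values $\omega(\out e)$ are defined in the mirrored way, starting from $\omega(\out\rho)=\Omega$ and using the negative clauses. This gives \eqref{eq:exp} in all cases. Take $\Omega$ so large that $\omega\geq1$ throughout.

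Now place the inner ends and the spare vertices at the vertices of a fixed convex polygon in the Euclidean plane, and let $\epsilon>0$ be small. If $\theta(s)>0$, move $\iota_s$ toward the midpoint of its two neighbors in this polygon, multiplying its distance from that midpoint by $\epsilon^{\theta(s)}$. At most one vertex of each block moves. Then lay each arc $s$ along the appropriate side, starting at $\iota_s$ and with length $\epsilon^{\omega(s)}$. Divide $\inn\rho$ into equal parts.

Consider an imposed comparison $\langle s,t\rangle$, and normalize the functionals to be Euclidean distances. Because of the spare vertices, the lines of the edges in one block stay at a distance bounded away from $0$ from all other blocks. The exterior angle at $\iota_s$ has order $\epsilon^{\theta(s)}$. Hence, uniformly on $Z$,
\[X(p)=\Theta(1),\quad X(q)-X(p)=\Theta\big(\epsilon^{\theta(s)+\omega(t)}\big),\quad X(d)=O\big(\epsilon^{\omega(\bar s)+\theta(\bar s)-\theta(s)}\big).\]
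By \eqref{eq:exp}, $X(d)=O(\epsilon)\cdot(X(q)-X(p))$. So for small $\epsilon$, all comparisons hold strongly.

The weight of an arrow $e\to f$ of a fork is $\Theta(\epsilon^{c})$, where $c\geq0$ is the amount by which $\omega(\inn f)$ exceeds the smaller of the two values at that fork; the same holds for $e\to g$. Suppose that $y_i\leq0$. Then $\omega>\Omega$ on the in-arc of the variable $i$. Along the path from $\rho$ to $i$ through the forks for $P$, the value $\omega(\inn\,\cdot)$ increases at each step by at most the corresponding $c$, and it decreases at unweighted arrows. By \eqref{eq:root}, these amounts $c$ add up to at least $L$. Thus $\alpha_{P,i}=O(\epsilon)$.

Fix a sufficiently small $\epsilon$. To make the polygon strictly convex, push each vertex that lies inside a side outward, by a small constant times the product of its distances to the ends of that side. All strict inequalities survive, and part 2 of Proposition \ref{prop:system} provides $\phi$.
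\end{proof}

\section{Topology and complexity of realization spaces}

We are now in a position to prove the results announced in the introduction. In the first one, the missing faces of a complex serve as the negative clauses.

\begin{theorem}\label{thm:retract}
Every nonempty finite simplicial complex $\Gamma$ is a homotopy retract of the realization space of a neighborly $4$-polytope.
\end{theorem}

\begin{proof}
Let $[n]$ be the vertex set of $\Gamma$, and regard $|\Gamma|$ as a subset of the standard simplex in $\R^n$. Let $\Phi$ have the single positive clause $P=[n]$, and let its negative clauses be the minimal non-faces of $\Gamma$. Thus $k=n$.

On $\RS(\Delta_\Phi)$, put $\mu_i=\max(\alpha_{P,i}-\frac1{2n},0)$. These functions do not vanish simultaneously, as $\sum_i\alpha_{P,i}=1$. Suppose that $\mu_i>0$ for all $i$ in a minimal non-face $N$. Then Proposition \ref{prop:alpha} gives $\alpha_{N,i}<1/n$ for all $i\in N$, which contradicts $\sum_{i\in N}\alpha_{N,i}=1$. Therefore $\psi=\mu/\sum_i\mu_i$ is a continuous map $\RS(\Delta_\Phi)\to|\Gamma|$.

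For $z\in|\Gamma|$, put $y_i(z)=2nz_i-1$. Some coordinate of $z$ is at least $1/n$, and every non-face contains an $i$ with $z_i=0$. So Proposition \ref{prop:section} applies with $\eta=1/(2n)$ and gives a map $\phi\colon|\Gamma|\to\RS(\Delta_\Phi)$. In particular, $\Delta_\Phi$ is the boundary complex of a neighborly $4$-polytope. If $z_i=0$, then $\mu_i(\phi(z))=0$. Hence $\psi(\phi(z))$ lies in the smallest face containing $z$, and the straight-line homotopy joins $\psi\circ\phi$ to the identity.
\end{proof}

\begin{corollary}\label{cor:higher}
For each $d\geq4$, every nonempty finite simplicial complex is a homotopy retract of the realization space of a $\lfloor d/2\rfloor$-neighborly simplicial $d$-polytope.
\end{corollary}

\begin{proof}
Gale sewing \cite{Padrol} turns a neighborly $2j$-polytope into a neighborly $(2j+2)$-polytope by two lexicographic extensions of the dual oriented matroid. Such extensions preserve the homotopy type of the realization space, and the face lattice of an even-dimensional neighborly polytope determines its oriented matroid; see \cite[Section 2]{AP}. This settles the case of even $d$.

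To pass from $2j$ to $2j+1$, add a coordinate and replace one vertex $x$ by $(x/2,1)$ and $(x/2,-1)$. The resulting one-point suspension is simplicial and $j$-neighborly. This defines a continuous map of realization spaces, and taking the vertex figure at one of the two new vertices is a left inverse.
\end{proof}

\begin{theorem}\label{thm:components}
For every $n$, there is a neighborly $4$-polytope with $O(n)$ vertices whose realization space has at least $2^n$ connected components.
\end{theorem}

\begin{proof}
Take $2n$ variables, and let each pair $\{2j-1,2j\}$ be both a positive clause $P_j$ and a negative clause $N_j$. If $\alpha_{P_j,2j}=1/2$ at some realization, then Proposition \ref{prop:alpha} makes both numbers $\alpha_{N_j,i}$ smaller than $1/4$, which is impossible. So the signs of the $n$ functions $\alpha_{P_j,2j}-1/2$ are constant on each component. By Proposition \ref{prop:section}, applied with $y_{2j}=-y_{2j-1}=\pm1$ and $\eta=1/2$, all $2^n$ sign patterns occur.
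\end{proof}

\begin{theorem}\label{thm:hard}
Deciding whether a neighborly $3$-sphere, given by its list of facets, is polytopal is NP-hard.
\end{theorem}

\begin{proof}
Satisfiability of monotone formulas with $k\leq3$ is NP-complete \cite[Problem LO2]{GJ}, and $\Delta_\Phi$ is constructed in polynomial time. If $\Phi$ is satisfiable, then $\Delta_\Phi$ is polytopal by Proposition \ref{prop:section}. Conversely, given a realization, declare $i$ true if $\alpha_{P,i}\geq1/k$ for some positive clause $P$ containing $i$. Then every positive clause contains a true variable. Every negative clause $N$ contains an $i$ with $\alpha_{N,i}\geq1/k$, and this variable is false by Proposition \ref{prop:alpha}.
\end{proof}

Our necessary and sufficient conditions differ by a constant factor, and we do not control the fibers of the map $\psi$. For this reason our method does not answer the following two questions.

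\begin{question}
Is every nonempty finite simplicial complex homotopy equivalent to the realization space of a neighborly $4$-polytope?
\end{question}

\begin{question}
Is the polytopality of neighborly $3$-spheres complete for the existential theory of the reals?
\end{question}

\end{document}
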